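\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\title{Beyond $\poly(1/\eps)$ time for Horn's problem and quantum marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Horn's problem asks for Hermitian matrices with prescribed spectra whose sum also has a prescribed spectrum. The hive model of Knutson and Tao decides in polynomial time whether such matrices exist. Known algorithms that construct them to accuracy $\eps$, however, take time polynomial in $1/\eps$, or pseudo-polynomial in the spectra. For the related quantum marginal problem, no polynomial-time algorithm is known even for deciding existence.

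We give a deterministic algorithm that constructs a solution of Horn's problem in time polynomial in the bit length of the spectra and in $\log(1/\eps)$. The same algorithm decides membership in the Kronecker polytope of format $k\times m\times n$, where $k\le m\le n$, and constructs a state with the given marginals. The time is $n^{O(\min\{k,\sqrt n\})}$ times a polynomial in the bit length and $\log(1/\eps)$. This is polynomial for fixed $k$ and subexponential in general. The algorithm is a Dikin-type walk that is allowed to leave the group orbit. Its analysis resembles Kook's selective expansion of bottleneck terms, and shows that a point where the walk stalls yields an exact violated inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the complexity of constructing matrices and tensors from spectral data. Throughout, a spectrum is listed in nonincreasing order, rational inputs are written in binary, and $b$ is their total bit length. Two spectra are \emph{$\eps$-close} if corresponding entries differ by at most $\eps$.

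\paragraph{Horn's problem.}
Given $\lambda^0,\dots,\lambda^m\in\R^n$, we want Hermitian matrices $A_1,\dots,A_m$ such that $A_j$ has spectrum $\lambda^j$ and $A_1+\dots+A_m$ has spectrum $\lambda^0$. Horn \cite{Hor62} conjectured a description of the feasible spectra for $m=2$. It was proved through the work of Klyachko \cite{Kly98} and of Knutson and Tao \cite{KT99}; see the survey \cite{Ful00}. Hives turn feasibility into a linear program, so the \emph{decision} problem is in $\mathsf P$ \cite{MNS12,BI13}. The same is true for general quivers \cite{VW23}. These algorithms do not produce the matrices.

\paragraph{Quantum marginals.}
Let $\psi\in\C^{n_1}\otimes\dots\otimes\C^{n_d}$, and let $M_i$ be its flattening with $n_i$ rows. The $i$-th \emph{marginal} of $\psi$ is $M_iM_i^*$. The one-body quantum marginal problem asks for a unit vector $\psi$ whose marginals have given spectra $p^1,\dots,p^d$. The feasible spectra form a polytope \cite{Kir84}. For $d=3$ it is called the \emph{Kronecker polytope}, since it describes the asymptotic support of the Kronecker coefficients of the symmetric group \cite{Kly04,CM06}. B\"urgisser, Christandl, Mulmuley, and Walter \cite{BCMW17} placed membership in $\mathsf{NP}\cap\mathsf{coNP}$. Whether it is in $\mathsf P$ is a central question about moment polytopes.

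\paragraph{Scaling algorithms.}
Both problems ask for a point with a prescribed image under a \emph{moment map}. The standard method draws a random starting point and minimizes a geodesically convex function over its orbit under a product of general linear groups. In this way Franks \cite{Fra18} solved Horn's problem in time $\poly(n,b,1/\eps)$. B\"urgisser, Franks, Garg, Oliveira, Walter, and Wigderson \cite{BFG18} obtained the same guarantee for quantum marginals. First-order methods on moment polytopes continue to be developed \cite{DSW26}, and their cost remains polynomial in $1/\eps$.

\paragraph{Toward high accuracy.}
For operator scaling with \emph{uniform} marginals, a second-order method achieves time polynomial in $\log(1/\eps)$ \cite{AGL18}. Reducing prescribed spectra to the uniform case, however, enlarges the instance by their common denominator, which can be exponential in $b$. The general second-order and interior-point methods of \cite{BFG19,HNW23} depend polynomially on an inverse weight margin or on a diameter. Franks and Reibold \cite{FR21} showed that both quantities can be exponentially large for tensors.

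This leaves two questions, which are instances of the high-accuracy problems left open in \cite{Fra18,BFG18,BFG19}. \emph{Can a solution of Horn's problem be constructed in time $\poly(n,b,\log(1/\eps))$? Can exact membership in the Kronecker polytope be decided efficiently?} To our knowledge, all previous algorithms for the second question take time exponential in the dimension or in $b$, even when one party has bounded dimension $k\ge3$.

\subsection{Results}

We answer the first question in full. All running times count bit operations.

\begin{thm}[Horn's problem]\label{thm:horn}
There is a deterministic algorithm that takes rational spectra $\lambda^0,\dots,\lambda^m\in\R^n$ and a rational $\eps\in(0,1)$, runs in time $\poly(m,n,b,\log\frac1\eps)$, and decides exactly whether Horn's problem has a solution. If it does, the algorithm outputs rational symmetric matrices $A_1,\dots,A_m$ such that the spectrum of $A_j$ is $\eps$-close to $\lambda^j$ and the spectrum of $\sum_jA_j$ is $\eps$-close to $\lambda^0$.
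\end{thm}

The new part of this theorem is the construction. For quantum marginals, the decision procedure is also new. Given $d\ge3$ and $n_1\le\dots\le n_d$, put $N:=\sum_in_i$ and
\begin{equation}\label{eq:sigma}
\sigma:=\min\bigl\{n_1+\dots+n_{d-2},\ d\,(\lfloor\sqrt N\rfloor+1)\bigr\}\,.
\end{equation}

\begin{thm}[Quantum marginals]\label{thm:qmp}
There is a deterministic algorithm that takes rational probability vectors $p^i\in\R^{n_i}$ for $i\in[d]$ and a rational $\eps\in(0,1)$, runs in time
\[
N^{O(\sigma)}\cdot\poly\bigl(n_1\cdots n_d,\,b,\,\log\tfrac1\eps\bigr)\,,
\]
and decides exactly whether some unit vector has marginal spectra $p^1,\dots,p^d$. If so, it outputs a real rational tensor whose marginal spectra are $\eps$-close to $p^1,\dots,p^d$.
\end{thm}

For $d=3$ we have $\sigma\le n_1$ and $\sigma=O(\sqrt{n_3})$. Thus Kronecker membership is in $\mathsf P$ whenever one party has bounded dimension. Equivalently, for a bipartite mixed state of bounded rank, one can decide in polynomial time whether a global spectrum is compatible with two local spectra. For format $n\times n\times n$, the time is $2^{O(\sqrt n\log n)}\poly(b,\log\frac1\eps)$.

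The proof also improves the $n^{O(n)}$ bound of \cite{BCMW17} on the size of the defining inequalities.

\begin{cor}[Small inequalities]\label{cor:facets}
Among triples of nonincreasing probability vectors, the Kronecker polytope of format $n\times n\times n$ is cut out by linear inequalities with integer coefficients of absolute value $n^{O(\sqrt n)}$.
\end{cor}

\subsection{Technical overview}

A standard gadget reduces both problems to solving $\mu(v)=\theta$. Here $\mu$ is a quadratic map from a vector space to tuples of symmetric matrices, and $\theta$ is a tuple of scalar matrices. Write $E:=\mu(v)-\theta$ and $\delta:=\norm E$, and let $L_v$ be the derivative of $\mu$ at $v$.

\paragraph{A local metric.}
Neither problem asks us to scale a given point, so we may move in any direction. We measure a step $w$ by
\begin{equation}\label{eq:metric}
\norm w_v^2:=\frac{\norm w^2}{\delta}+\frac{\norm{L_vw}^2}{\delta^2}\,.
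\end{equation}
Since $L_v$ is linear in $v$, this metric changes little inside its own small balls, no matter how small $\delta$ is. These balls play the role of Dikin ellipsoids. We show that on a feasible instance, a step of bounded local length always reduces $\delta$ by a fixed fraction.

\paragraph{A parallel with Dikin walks.}
Kook \cite{Koo26} justified longer steps for the Dikin walk by a selective higher-order expansion. Only the term that blocks progress is expanded further. It is split into a base-point part, which has extra structure, and a remainder, which is bounded crudely. A suitable orthonormal frame removes irrelevant rotations. Our analysis has a similar structure. We use none of the estimates of that paper, and we need no Wiener chaos, because our base-point term can be made to vanish exactly.

\subparagraph{(1) Isolating the bottleneck.}
Along a direction $u$,
\[
\norm{\mu(v+tu)-\theta}^2=\delta^2+2t\inner{E,L_vu}+t^2\bigl(2\inner{E,\mu(u)}+\norm{L_vu}^2\bigr)+O(t^3)\,.
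\]
If the linear term gives no progress, then an approximation $Z$ of $E/\delta$ almost annihilates $v$. In the quadratic term, the useful part $\inner{E,\mu(u)}$ has size $\delta$. The bottleneck $\norm{L_vu}^2$ can be larger by a factor $1/\delta$, and it is the only term we expand again.

\subparagraph{(2) Choosing the base point.}
In an eigenframe of $Z$, we extract from $Z$ a short integer vector $H$ with a compatible sign pattern. The base point $v_0$ is the part of $v$ that $H$ annihilates exactly. In $L_vu=L_{v_0}u+L_{v-v_0}u$, the remainder is much smaller than $\sqrt\delta\,\norm u$. If $L_{v_0}$ has a kernel vector in the negative eigenspace of $H$, that vector gives progress. If it has none, a classical rank criterion shows that $H$ defines an inequality valid for all feasible targets, and $\theta$ violates it.

\subparagraph{(3) Bounding the integer vector.}
The rate of progress is inverse polynomial in $\norm H_\infty$. For Horn's problem, each sign constraint involves two variables, and $H$ has entries in $\{0,\pm1\}$. For tripartite states each constraint involves three variables, which in general allows exponentially large entries. At a stalled point, however, a dimension count forbids a negative $s\times s\times s$ subcube once $s^2>N$. So $O(\sqrt N)$ variables meet every relevant constraint.

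\paragraph{Other sources.}
That the squared norm of a moment map has no spurious local minima goes back to Kirwan \cite{Kir84}. Our main estimate is a quantitative version of this fact which holds uniformly at every scale $\delta$. The rank criterion appears in \cite{Sch92,BS00,Res10,VW17}, and the gadget for prescribed spectra is the star quiver of \cite{CG02}. Our first-order step is the Levenberg--Marquardt step with damping proportional to the residual \cite{FY05}. Sign-compatible decompositions are standard in linear programming \cite{ENV22}. The count in (3) resembles the one that bounds the subrank of a generic tensor \cite{DMZ22}. Leaving the orbit to speed up scaling was used in \cite{KLLR18} for the Paulsen problem; see \cite{Pau26} for recent bounds on that problem. The existence of real solutions, which our proof recovers, is known from \cite{OS00}.

\subsection{Discussion}

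We do not obtain a polynomial-time algorithm for the Kronecker polytope of unrestricted format. The only superpolynomial factor comes from the size of $H$ in Lemma~\ref{lem:round}. Making the dependence on it logarithmic would put membership in $\mathsf P$. Our method also says nothing about the moment polytope of a \emph{given} tensor, since the walk changes the orbit. We have not optimized exponents: for two summands, our bound for Horn's problem is $O(n^{16}(b+\log\frac n\eps))$ iterations.

\section{Preliminaries}

\subsection{Tensor systems and moment maps}

A \emph{system} has vertices $i$ with dimensions $n_i$, and blocks. Each block $B$ is a set of distinct vertices, each carrying a sign $\epsilon_{B,i}=\pm1$. Let $d\ge2$ bound the number of vertices in a block, and put
\[
V:=\bigoplus_B\bigotimes_{i\in B}\R^{n_i}\,,\qquad V_\C:=V\otimes\C\,,\qquad r:=\sum_in_i\,.
\]
The group $G:=\prod_i\mathrm{GL}(n_i,\C)$ acts on the $i$-th factor of a block by $g_i$ if the sign is $+$, and by $g_i^{-\T}$ if it is $-$. The subgroup $K:=\prod_i\mathrm U(n_i)$ acts unitarily. For a tuple $X=(X_i)$ of matrices, $\pi(X)$ denotes the induced Lie algebra action. On a block, it is the sum over $i$ of $X_i$ or $-X_i^\T$ acting on the $i$-th factor. Tuples carry the Frobenius inner product and norm, so $\norm{\pi(X)}_{\mathrm{op}}\le d\norm X$.

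The \emph{moment map} sends $v\in V_\C$ to the Hermitian tuple $\mu(v)$ defined by
\[
\inner{\mu(v),X}=\inner{v,\pi(X)v}\qquad\text{for all Hermitian tuples }X\,.
\]
It satisfies $\mu(kv)=k\mu(v)k^*$ for $k\in K$. For a single block with positive signs, $\mu$ lists the marginals. A block with two vertices of opposite signs is a matrix $A$, whose rows belong to the positive vertex (the \emph{head}) and whose columns belong to the negative one (the \emph{tail}). It contributes $AA^*$ at the head and $-A^*A$ at the tail.

Our algorithm works in the real space $V$, where $\mu(v)$ is real symmetric. For $v,w\in V$,
\begin{equation}\label{eq:expand}
\mu(v+w)=\mu(v)+L_vw+\mu(w)\,,
\end{equation}
where the symmetric tuple $L_vw$ is defined by $\inner{L_vw,X}=2\inner{\pi(X)v,w}$ for symmetric $X$. Hence
\begin{equation}\label{eq:basic}
L_v^*X=2\pi(X)v\,,\qquad\norm{L_vw}\le2d\,\norm v\norm w\,,\qquad\norm{\mu(w)}\le d\,\norm w^2\,.
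\end{equation}

We identify real diagonal tuples $H$ with vectors in $\R^r$. The operator $\pi(H)$ is diagonal in the standard basis of $V$. Its diagonal entries are the \emph{weights}
\[
\omega(H)=\sum_{i\in B}\epsilon_{B,i}\,H_{i,a_i}\,,
\]
one for each block $B$ and multi-index $(a_i)_{i\in B}$. Let $V^{H\ge0}$ and $V^{H<0}$ be the spans of the basis vectors with $\omega(H)\ge0$ and $\omega(H)<0$.

\subsection{Obstructions}

A \emph{target} is a tuple $\theta=(\theta_iI_{n_i})$ with $\theta_i\in\R$. It is \emph{feasible} if $\mu(v)=\theta$ for some $v\in V_\C$.

\begin{defn}
A vector $H\in\Z^r$ is \emph{valid} if $K\cdot V_\C^{H\ge0}=V_\C$. It is an \emph{obstruction} for $\theta$ if it is valid and $\inner{H,\theta}<0$.
\end{defn}

Let $H\neq0$ be valid, and write any $v\in V_\C$ as $kv'$ with $k\in K$ and $v'\in V_\C^{H\ge0}$. Then $\inner{H,\mu(v')}\ge0$. Since $\theta$ commutes with $K$,
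\begin{equation}\label{eq:gap}
\norm{\mu(v)-\theta}=\norm{\mu(v')-\theta}\ge\frac{\inner{H,\mu(v')-\theta}}{\norm H}\ge\frac{-\inner{H,\theta}}{\norm H}\,.
\end{equation}
In particular, a feasible target has no obstruction. The following classical criterion is proved in \S\ref{app:rank}.

\begin{lem}[Rank criterion]\label{lem:rank}
Let $H\in\Z^r$ and $v_0\in V^{H\ge0}$. Suppose that no nonzero $u\in V^{H<0}$ is orthogonal to $\pi(X)v_0$ for all real tuples $X$. Then $H$ is valid.
\end{lem}

\subsection{Prescribed spectra}\label{sec:legs}

Suppose we want $\mu_i(v)$ to have spectrum $p_1\ge\dots\ge p_n$ at a vertex $i$ of dimension $n$. Attach to $i$ a \emph{leg}, consisting of new vertices of dimensions $1,\dots,n-1$ and matrix blocks $Y_j$ of size $(j+1)\times j$ for $1\le j<n$. The tail of $Y_j$ is the new vertex of dimension $j$. Its head is the next new vertex, or $i$ when $j=n-1$. With the convention $Y_0Y_0^*=0$, choose the target so that the equations read
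\begin{equation}\label{eq:legs}
Y_{j-1}Y_{j-1}^*-Y_j^*Y_j=(p_{n-j+1}-p_{n-j})\,I_j\quad(1\le j<n)\,,\qquad\mu_i(v)+Y_{n-1}Y_{n-1}^*=p_1I_n\,.
\end{equation}

\begin{lem}[Legs]\label{lem:legs}
If $\mu_i(v)$ has spectrum $p$, then \eqref{eq:legs} has a complex solution. Conversely, if each equation in \eqref{eq:legs} holds up to error $\eps\ge0$ in operator norm, then the spectrum of $\mu_i(v)$ is $n\eps$-close to $p$.
\end{lem}

The proof is in \S\ref{app:legs}. We apply the lemma to two systems.

\paragraph{The Horn system.}
By adding multiples of the identity, assume $\lambda^j\ge0$ for $j\ge1$. Take vertices $0,\dots,m$ of dimension $n$, and blocks $X_j$ with head $0$ and tail $j$. Then $\mu_0=\sum_jX_jX_j^*$ and $\mu_j=-X_j^*X_j$. Attach legs for the spectra $\lambda^0$ and $-\lambda^j$, the latter reordered. The resulting target is feasible if and only if Horn's problem is: take $A_j=X_jX_j^*$ in one direction and $X_j=A_j^{1/2}$ in the other. For this system we set $d:=2$ and $\sigma:=0$.

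\paragraph{The marginal system.}
Take $d$ vertices, called \emph{parties}, and one block containing all of them with positive signs. Attach a leg for $p^i$ to party $i$. The resulting target is feasible if and only if the marginal problem is. Here $r\le N^2$, and $\sigma$ is given by \eqref{eq:sigma}.

\section{A Dikin-type walk for the moment map}

Fix one of these two systems and any target $\theta$. Put
\begin{equation}\label{eq:params}
\kappa:=(14dr)^\sigma\,,\qquad\tau:=\frac1{4\kappa r^2}\,,\qquad\eta:=\frac{\tau^2}{8d^2}\,,\qquad\beta:=\frac{\eta^2}{64d^2}=\frac1{2^{20}d^6\kappa^4r^8}\,.
\end{equation}
For $v\in V$, we keep writing $E=\mu(v)-\theta$ and $\delta=\norm E$.

\begin{defn}[Stalled point]\label{def:stall}
A point $v\in V$ with $\delta>0$ is \emph{stalled} if there is a symmetric tuple $Z$ with
\begin{equation}\label{eq:S1}
\norm{Z-E/\delta}\le\eta\,,\qquad\norm{\pi(Z)v}\le\eta\sqrt\delta\,,
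\end{equation}
and if, in addition,
\begin{equation}\label{eq:S2}
\inner{u,\pi(E)u}+\norm{L_vu}^2\ge-\eta\delta\,\norm u^2\qquad\text{for all }u\in V\,.
\end{equation}
\end{defn}

Our main estimate is the following.

\begin{prop}\label{prop:main}
If some point is stalled, then $\theta$ has an obstruction $H$ with $\norm H_\infty\le\kappa$.
\end{prop}

\subsection{Proof sketch}

In \S\ref{sec:step} we show that from any point that is not stalled, one can compute a step that multiplies $\delta$ by at most $1-\beta$. Since $\beta$ does not depend on $\delta$, Proposition~\ref{prop:main} then gives linear convergence on feasible instances. The proof of the proposition has two parts. In \S\ref{sec:round} we write a small perturbation of $Z$ as a sign-compatible combination of short integer vectors. In \S\ref{sec:base} we take the largest summand, expand the bottleneck term around the base point that it defines, and apply the rank criterion.

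\subsection{One step of the walk}\label{sec:step}

Let $\delta>0$, and let $\hat\delta$ be the power of two with $\delta\le\hat\delta<2\delta$. Write $L:=L_v$. The walk computes up to two candidate steps.
\begin{enumerate}
\item The first-order step is $w_1:=-(L^*L+\nu I)^{-1}L^*E$, where $\nu:=2d\hat\delta$.
\item Consider the quadratic form $Q(u):=\inner{u,\pi(E)u}+\norm{Lu}^2+\frac12\eta\hat\delta\,\norm u^2$ on $V$. If it is not positive semidefinite, find $w_2$ with $Q(w_2)<0$. Multiply $w_2$ by a signed power of two so that
\[
\inner{E,Lw_2}\le0\,,\qquad\frac{\eta\hat\delta}{16d^2}\le\norm{w_2}^2\le\frac{\eta\hat\delta}{4d^2}\,.
\]
\end{enumerate}
A candidate $w$ is \emph{successful} if $\norm{\mu(v+w)-\theta}\le(1-\beta)\delta$. The walk takes a successful step if there is one, and otherwise reports that $\theta$ is infeasible.

\begin{lem}[Progress]\label{lem:step}
Every candidate has norm at most $\sqrt\delta$. If no candidate is successful, then $v$ is stalled.
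\end{lem}

\begin{proof}
Let $R:=E+Lw_1$. The definition of $w_1$ gives $L^*R=-\nu w_1$. Expanding $\delta^2=\norm{R-Lw_1}^2$, we get
\[
D:=\delta^2-\norm R^2=2\nu\norm{w_1}^2+\norm{Lw_1}^2\,.
\]
Since $\nu\ge2d\delta$, this implies $\norm{w_1}^2\le\delta/(4d)$. By \eqref{eq:expand} and \eqref{eq:basic},
\[
\norm{\mu(v+w_1)-\theta}\le\norm R+d\norm{w_1}^2\le\delta-\frac D{2\delta}+\frac{dD}{2\nu}\le\delta-\frac D{4\delta}\,.
\]
Thus $w_1$ is successful if $D>\eta^2\delta^2/d$. Otherwise, put $Z:=R/\delta$. Then $\norm{Z-E/\delta}^2\le D/\delta^2\le\eta^2$. Using $2\pi(R)v=-\nu w_1$ and $\nu\le4d\delta$,
\[
\norm{\pi(Z)v}^2=\frac{\nu^2\norm{w_1}^2}{4\delta^2}\le\frac{\nu D}{8\delta^2}\le\eta^2\delta\,.
\]
So \eqref{eq:S1} holds whenever $w_1$ is not successful.

If $Q$ is positive semidefinite, then \eqref{eq:S2} holds because $\hat\delta<2\delta$. Otherwise $w_2$ exists and $\norm{w_2}^2\le\delta$. Since $\inner{E,Lw_2}\le0$ and $Q(w_2)<0$,
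\begin{align*}
\norm{E+Lw_2+\mu(w_2)}^2
&\le\delta^2+2\inner{w_2,\pi(E)w_2}+2\norm{Lw_2}^2+2d^2\norm{w_2}^4\\
&\le\delta^2-\eta\hat\delta\,\norm{w_2}^2+2d^2\norm{w_2}^4\\
&\le\delta^2-\tfrac12\eta\hat\delta\,\norm{w_2}^2\le(1-2\beta)\,\delta^2\,.
\end{align*}
Hence $w_2$ is successful whenever it exists. This proves the lemma.
\end{proof}

\subsection{Decomposition into short integer vectors}\label{sec:round}

Definition~\ref{def:stall} is invariant under $v\mapsto kv$ and $Z\mapsto kZk^\T$ for $k\in\prod_i\mathrm O(n_i)$. At a stalled point we may therefore choose the frame so that $Z$ is diagonal, with $Z_{i,1}\le\dots\le Z_{i,n_i}$ at every vertex. We keep this frame for the rest of the proof of Proposition~\ref{prop:main}. Dividing \eqref{eq:S2} by $\delta$ and using \eqref{eq:S1} gives
\begin{equation}\label{eq:S3}
\inner{u,\pi(Z)u}+\frac{\norm{L_vu}^2}\delta\ge-2d\eta\qquad\text{for all unit }u\in V\,.
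\end{equation}

We need one fact about polyhedral cones, proved in \S\ref{app:rays}.

\begin{lem}[Extreme rays]\label{lem:rays}
Let $S$ be a set of at most $\sigma$ coordinates of $\R^r$. Let $\mathcal C$ be a pointed cone defined by homogeneous inequalities with coefficients in $\{0,\pm1\}$. Suppose each inequality involves at most $d$ coordinates, of which at most two lie outside $S$. Then every extreme ray of $\mathcal C$ contains a nonzero integer vector $H$ with $\norm H_\infty\le(14dr)^\sigma$.
\end{lem}

\begin{lem}[Sign-compatible decomposition]\label{lem:round}
At a stalled point, there is $Z'\in\R^r$ such that $\norm{Z'-Z}_\infty\le2d\eta$ and
\[
Z'=\sum_{j=1}^rt_jH_j\,,\qquad t_j\ge0\,,\quad H_j\in\Z^r\,,\quad\norm{H_j}_\infty\le\kappa\,.
\]
Moreover, if $\omega$ is a weight or a coordinate functional, then the numbers $\omega(H_1),\dots,\omega(H_r)$ are all nonnegative or all nonpositive.
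\end{lem}

\begin{proof}
Once $Z'$ is chosen, the \emph{sign constraint} of $\omega$ is $\omega(H)\ge0$ if $\omega(Z')\ge0$, and $\omega(H)\le0$ otherwise. We construct a cone $\mathcal C\ni Z'$ that satisfies the hypotheses of Lemma~\ref{lem:rays} and on which all sign constraints hold. The constraints of the coordinate functionals make it pointed. Carath\'eodory's theorem then writes $Z'$ as a nonnegative combination of at most $r$ extreme rays, and we pad with zero vectors if necessary.

For the Horn system, take $Z':=Z$ and $S:=\emptyset$, and let $\mathcal C$ be defined by all sign constraints. For the marginal system with $\sigma=n_1+\dots+n_{d-2}$, do the same, but let $S$ consist of the coordinates of the first $d-2$ parties.

It remains to treat the marginal system with $\sigma=ds$, where $s:=\lfloor\sqrt N\rfloor+1$. Let $S$ consist of the first $\min\{s,n_i\}$ coordinates of each party $i$. Obtain $Z'$ from $Z$ by adding $2d\eta$ to all coordinates of the first party. Define $\mathcal C$ by
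\begin{itemize}
\item the sign constraints of all coordinate functionals and of all weights that involve at most two coordinates outside $S$;
\item the inequalities $H_{i,1}\le\dots\le H_{i,n_i}$ for each party $i$.
\end{itemize}
This cone contains $Z'$, and Lemma~\ref{lem:rays} applies to it. We show that each omitted weight $\omega$ is nonnegative on $\mathcal C$.

Such a weight belongs to the tensor block, and its multi-index has $a_i>s$ for all $i$ in some set $J$ of three parties. Let $W$ be the span of the basis vectors of the tensor block with $a_i\le s$ for $i\in J$ and $a_i=1$ for $i\notin J$. Then $\dim W=s^3$. For $u\in W$, the tuple $L_vu$ vanishes at the leg vertices. At party $i$ it equals $U_iM_i^\T+M_iU_i^\T$, where $U_i$ and $M_i$ are the flattenings of $u$ and of the tensor block of $v$. Only the first $s$ rows of $U_i$ can be nonzero, so $U_iM_i^\T=0$ amounts to at most $sn_i$ linear equations on $u$. Since $sN<s^3$, there is a unit vector $u\in W$ with $L_vu=0$.

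Let $\omega_J$ be the weight with index $s$ on $J$ and index $1$ elsewhere. Because $Z$ is sorted, $\omega_J(Z)$ is the largest eigenvalue of $\pi(Z)$ on $W$. By \eqref{eq:S3},
\[
\omega_J(Z')=\omega_J(Z)+2d\eta\ge\inner{u,\pi(Z)u}+2d\eta\ge0\,.
\]
All coordinates of $\omega_J$ lie in $S$, so $\omega_J(H)\ge0$ is one of the inequalities defining $\mathcal C$. The ordering inequalities now give $\omega(H)\ge\omega_J(H)\ge0$ on $\mathcal C$, as required.
\end{proof}

\subsection{Expansion at the base point}\label{sec:base}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Take the decomposition of Lemma~\ref{lem:round}. By \eqref{eq:params} and \eqref{eq:S1},
\begin{equation}\label{eq:close}
\norm{Z'-E/\delta}\le\eta+2d\eta\sqrt r\le\frac1{4r}\,,
\end{equation}
so $\norm{Z'}\ge\frac12$. Choose $j$ maximizing $t_j\norm{H_j}$, and write $t:=t_j$ and $H:=H_j$. Then $t\norm H\ge1/(2r)$. Since $\norm H\le\kappa r$, we also have $t\ge2\tau$. We show that $H$ is an obstruction.

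\paragraph{The base point.}
The numbers $\omega(H)$ are integers. If $\omega(H)\ne0$, sign compatibility shows that $\omega(Z')$ has the same sign and that $|\omega(Z')|\ge t\ge2\tau$. Also, $|\omega(Z')-\omega(Z)|\le2d^2\eta\le\tau$. Therefore
\begin{equation}\label{eq:signs}
\omega(H)>0\ \Longrightarrow\ \omega(Z)\ge\tau\,,\qquad\omega(H)<0\ \Longrightarrow\ \omega(Z)\le-\tau\,.
\end{equation}
Let $v_0$ be the orthogonal projection of $v$ onto $\ker\pi(H)$. Both $\pi(H)$ and $\pi(Z)$ are diagonal, so \eqref{eq:signs} and \eqref{eq:S1} give
\begin{equation}\label{eq:remainder}
\norm{v-v_0}^2\le\frac{\norm{\pi(Z)v}^2}{\tau^2}\le\frac{\eta^2\delta}{\tau^2}=\frac{\tau^2\delta}{64d^4}\,.
\end{equation}

\paragraph{The inequality is violated.}
Sign compatibility for the coordinates gives $\inner{H,H_{j'}}\ge0$ for every $j'$. Hence $\inner{H,Z'}\ge t\norm H^2\ge\norm H/(2r)$. Together with \eqref{eq:close}, this yields
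\[
\inner{H,E}\ge\frac{\delta\norm H}{4r}\,.
\]
On the other hand, $\pi(H)v_0=0$, so by \eqref{eq:remainder},
\[
\inner{H,\mu(v)}=\inner{v-v_0,\pi(H)(v-v_0)}\le d\norm H\,\frac{\tau^2\delta}{64d^4}<\frac{\delta\norm H}{4r}\,.
\]
Thus $\inner{H,\theta}=\inner{H,\mu(v)}-\inner{H,E}<0$.

\paragraph{The inequality is valid.}
Suppose a unit vector $u\in V^{H<0}$ is orthogonal to $\pi(X)v_0$ for all real $X$. Then the base-point term $L_{v_0}u$ vanishes, and only the remainder is left. By \eqref{eq:basic} and \eqref{eq:remainder},
\[
\frac{\norm{L_vu}^2}\delta=\frac{\norm{L_{v-v_0}u}^2}\delta\le\frac{4d^2\norm{v-v_0}^2}\delta\le\frac\tau{16}\,.
\]
By \eqref{eq:signs}, $\inner{u,\pi(Z)u}\le-\tau$. Substituting both bounds into \eqref{eq:S3} gives
\[
\frac{15\tau}{16}\le2d\eta=\frac{\tau^2}{4d}\,,
\]
which is false since $\tau\le\frac14$. So no such $u$ exists, and Lemma~\ref{lem:rank} shows that $H$ is valid.
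\end{proof}

\subsection{Exact decision and bit complexity}

\begin{lem}\label{lem:dichotomy}
A real target $\theta$ is feasible if and only if it has no obstruction with $\norm H_\infty\le\kappa$.
\end{lem}

\begin{proof}
One direction is \eqref{eq:gap}. Suppose there is no such obstruction, and run the walk in exact real arithmetic from $v=0$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:step}, it either reaches $\delta=0$ or takes successful steps forever. In the latter case, the error after $k$ steps is at most $(1-\beta)^k\norm\theta$, and the next step has length at most the square root of this. The lengths are summable, so the iterates converge to a point $v$ with $\mu(v)=\theta$.
\end{proof}

\begin{lem}\label{lem:algo}
Let $\theta$ be rational with bit length $b'$, and let $\eps'\in(0,1)$ be rational. In deterministic time $\poly(\dim V,r,d,\kappa,b',\log\frac1{\eps'})$, one can decide whether $\theta$ is feasible and, if it is, find a rational $v\in V$ with $\norm{\mu(v)-\theta}\le\eps'$.
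\end{lem}

\begin{proof}
Let $q$ be the least common denominator of the $\theta_i$. Let $\eps_0$ be the largest power of two that is at most $\min\{\eps',1/(2q\kappa r)\}$, and let $\rho:=8(1+\norm\theta)/\beta$. Run the walk from $v=0$, and stop as soon as $\delta\le\eps_0$. After each successful step, round the new point to a fixed dyadic grid, fine enough that the rounding error $\xi$ satisfies
\[
\norm\xi\le\frac{\beta\eps_0}{2d\,(2\rho+1)}\,.
\]

We claim by induction that the error $\delta_k$ after $k$ steps is at most $(1-\beta/2)^k\norm\theta$, and that all points, before and after rounding, have norm at most $\rho$. While the walk runs, $\delta_k>\eps_0$. So a step and its rounding together move the point by at most $2\sqrt{\delta_k}$. These distances sum to at most $8\sqrt{\norm\theta}/\beta\le\rho$. By \eqref{eq:expand} and \eqref{eq:basic}, rounding then increases the error by at most $d(2\rho+1)\norm\xi\le\beta\delta_k/2$. This proves the claim.

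The walk therefore ends after $O(\beta^{-1}\log(2+\norm\theta/\eps_0))$ iterations, and all iterates have polynomial bit length. An iteration solves one rational linear system. It also tests one rational symmetric matrix for positive semidefiniteness, and finds a negative vector if the test fails. Gaussian elimination does both in polynomial time \cite{GLS88}. All norms are compared through their squares, which are rational.

If no candidate is successful at some iteration, then the current point is stalled by Lemma~\ref{lem:step}. So $\theta$ is infeasible, by Proposition~\ref{prop:main} and \eqref{eq:gap}. Otherwise the walk reaches $\delta\le\eps_0$. An obstruction with $\norm H_\infty\le\kappa$ would have $\inner{H,\theta}\le-1/q$, and \eqref{eq:gap} would give $\delta\ge1/(q\kappa\sqrt r)>\eps_0$. So there is none, and $\theta$ is feasible by Lemma~\ref{lem:dichotomy}.
\end{proof}

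\paragraph{Proof of the main claims.}

\begin{proof}[Proof of Theorem~\ref{thm:horn}]
The Horn system has $\kappa=1$, $r=O(mn^2)$, and $\dim V=O(mn^3)$. Apply Lemma~\ref{lem:algo} with $\eps':=\eps/n$. If the target is feasible, set $A_j:=X_jX_j^\T$. Since $X_jX_j^\T$ and $X_j^\T X_j$ have the same spectrum, Lemma~\ref{lem:legs} gives the stated accuracy. Finally, undo the shifts made in \S\ref{sec:legs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qmp}]
The marginal system has $\dim V=n_1\cdots n_d+O(N^3)$ and $\kappa\le(14N^3)^\sigma=N^{O(\sigma)}$. Apply Lemma~\ref{lem:algo} with $\eps':=\eps/N$, and output the tensor block of $v$. Lemma~\ref{lem:legs} gives the stated accuracy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:facets}]
Let $\theta(p)$ be the target of the marginal system for $p=(p^1,p^2,p^3)$. By \eqref{eq:gap} and Lemma~\ref{lem:dichotomy}, $p$ lies in the Kronecker polytope if and only if $\inner{H,\theta(p)}\ge0$ for every valid $H$ with $\norm H_\infty\le\kappa$. Validity does not depend on $p$. By \eqref{eq:legs}, each entry of $p$ occurs at no more than two vertices, with coefficient $\pm1$. Hence $\inner{H,\theta(p)}=\sum_i\theta_i(p)\tr H_i$ is an integer linear form in $p$, with coefficients of absolute value at most $2n\kappa=n^{O(\sqrt n)}$.
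\end{proof}

\appendix

\section{Deferred proofs}

\subsection{The rank criterion}\label{app:rank}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
The orthogonal complement of $V^{H\ge0}$ is $V^{H<0}$. So the hypothesis says that $V^{H\ge0}$ and the vectors $\pi(X)v_0$ together span $V$. Their complex span is then $V_\C$. This means that the morphism
\[
G\times V_\C^{H\ge0}\to V_\C\,,\qquad(g,v)\mapsto gv\,,
\]
has surjective differential at $(I,v_0)$. Its image contains a nonempty Euclidean open set and is constructible by Chevalley's theorem. It therefore contains a nonempty Zariski open set, and is dense in the Euclidean topology.

Let $P\subseteq G$ consist of the tuples with $(g_i)_{ac}=0$ whenever $H_{i,a}<H_{i,c}$. The matrix unit in position $(a,c)$ at vertex $i$ shifts eigenvalues of $\pi(H)$ by $H_{i,a}-H_{i,c}$. Hence the connected group $P$ preserves $V_\C^{H\ge0}$. The QR decomposition gives $G=KP$, so the image above equals $K\cdot V_\C^{H\ge0}$. This set is closed because $K$ is compact. Being closed and dense, it is all of $V_\C$.
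\end{proof}

\subsection{Legs}\label{app:legs}

\begin{proof}[Proof of Lemma~\ref{lem:legs}]
For the first claim, let $Y_j$ have a zero first row, and below it the diagonal matrix with entries $\sqrt{p_{n-j}-p_a}$ for $a=n-j+1,\dots,n$. These matrices satisfy the first $n-1$ equations, and $Y_{n-1}Y_{n-1}^*$ has eigenvalues $p_1-p_a$ for $a\in[n]$. Multiplying $Y_{n-1}$ on the left by a suitable unitary gives the last equation and does not affect the others.

For the converse, we show by induction on $j\ge0$ that the eigenvalues of $Y_jY_j^*$ can be matched within $j\eps$ to the numbers $p_{n-j}-p_a$ for $a=n-j,\dots,n$. This is clear for $j=0$. Given the statement for $j-1$, the $j$-th equation and Weyl's inequality match the eigenvalues of $Y_j^*Y_j$ within $j\eps$ to $p_{n-j}-p_a$ for $a=n-j+1,\dots,n$. The matrix $Y_jY_j^*$ has the same eigenvalues and one additional zero, which we match to $a=n-j$. This completes the induction.

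The last equation and Weyl's inequality now match the eigenvalues of $\mu_i(v)$ to $p$ within $n\eps$. Matching in sorted order minimizes the largest difference, so the two spectra are $n\eps$-close.
\end{proof}

\subsection{Extreme rays}\label{app:rays}

\begin{proof}[Proof of Lemma~\ref{lem:rays}]
Fix an extreme ray. The inequalities that are tight on it, read as equations, have a line as their solution set. Write a vector as $(x,y)$, where $y$ holds the coordinates in $S$. Form a graph on the coordinates of $x$, with an edge for each tight equation that involves two of them.

In each connected component, choose a root $x_0$ and a spanning tree. The tree equations express each variable of the component as
\[
x_a=\pm x_0+f_a(y)\,,
\]
where $f_a$ is an integer linear form whose coefficient vector has $\norm{f_a}_1\le d(r-1)$. After this substitution, each tight equation that involves the component becomes $cx_0+g(y)=0$, with $c\in\{0,\pm1,\pm2\}$ and an integer form $g$ satisfying $\norm g_1\le2dr$.

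Suppose that in some component, all of these equations have $c=0$. Set $y=0$, set $x_0=1$ in this component and extend along the tree, and set $x=0$ on the other components. This nonzero vector has entries in $\{0,\pm1\}$ and solves all tight equations. So it or its negative spans the ray.

Otherwise, each component has an equation with $c\ne0$. Solving for the roots gives $2x_a=h_a(y)$ for all $a$, with integer forms satisfying $\norm{h_a}_1\le6dr$. In particular $y\ne0$ on the ray, so $S\ne\emptyset$. Substituting into twice each tight equation gives integer equations in $y$ alone, each with coefficient $\ell_1$-norm at most $12dr+2d\le14dr$. Their solution set is a line in $\R^S$. Choose $|S|-1$ independent equations among them. A minor is bounded by the product of the $\ell_1$-norms of its rows, so Cramer's rule gives a nonzero integer solution with $\norm y_\infty\le(14dr)^{|S|-1}$. The integer vector $(h(y),2y)$ or its negative spans the ray, and its entries are at most $(14dr)^{|S|}\le(14dr)^\sigma$ in absolute value.
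\end{proof}

\end{document}
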